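\documentclass{amsart}
\usepackage{amssymb,color}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\op}[1]{\boldsymbol{#1}}
\newcommand{\df}[1]{{\color{blue}\emph{#1}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ct}{ct}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Spectrum and determinant of the local $\mathbb P^2$ mirror curve]{On the spectrum and the Fredholm determinant of the local $\mathbb{P}^2$ mirror curve}
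\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We solve the spectral problem of the quantised mirror curve of local $\bP^2$. For non-real $\hbar$, we obtain an explicit quantisation condition and prove a conjecture of Kashaev and Sergeev. For all $\hbar>0$, we prove the formula for the Fredholm determinant conjectured by Grassi, Hatsuda and Mari\~no.
\end{abstract}
\maketitle

\section{Introduction}
The topological string/spectral theory (TS/ST) correspondence of Grassi, Hatsuda and Mari\~no~\cite{GHM} predicts the Fredholm determinant of a quantised mirror curve in terms of enumerative invariants of the corresponding toric Calabi--Yau threefold, see \cite{Mar} for a review. It is accompanied by the exact quantisation condition conjectured by Wang, Zhang and Huang~\cite{WZH}. The basic example is local $\bP^2$, where the operator is
\begin{equation}\label{ham}
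\op H=e^{2\pi b\op x}+e^{2\pi b\op p}+e^{-2\pi b(\op x+\op p)},\quad [\op p,\op x]=\frac1{2\pi i},\quad \hbar=2\pi b^2.
\end{equation}

For $\hbar>0$, the inverse of $\op H$ is of trace class~\cite{KM} and the Weyl law is known~\cite{LST}. The value $\hbar=2\pi$ has been studied by Hodge-theoretic methods in \cite{DKS}, and formal quantum periods in \cite{ACDKV,CGG,Hua}. To our knowledge, both conjectures have remained open for general $\hbar$. For $|b|=1$, Kashaev and Sergeev~\cite{KS} found analytic substitutes for the divergent solutions of the Schr\"odinger equation and built from them an Ansatz for eigenfunctions. It contains an auxiliary parameter $\zeta$, and they conjectured that the resulting eigenvalues and eigenvectors do not depend on it. See also \cite{GM} for complex $\hbar$.

In this paper, we treat all $\hbar\in\C\setminus\,]-\infty,0]$. For non-real $\hbar$, Theorem~\ref{thm1} shows that the Ansatz of \cite{KS} gives exactly the joint eigenfunctions of $\op H$ and its modular dual, whatever $\zeta$ is, and it gives a quantisation condition without auxiliary parameters. For $|b|=1$, these eigenfunctions form an orthogonal basis. For all $\hbar>0$, Theorem~\ref{thm2} proves the TS/ST formula
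\[
\det(1+e^{\mu}\op H^{-1})=\sum_{n\in\Z}e^{\mathsf J(\mu+2\pi in)}\qquad(\Re\mu\text{ large}),
\]
including the closed form of the constant $A(\hbar)$ proposed in \cite{GHM}. It also proves the condition of \cite{WZH} for all but finitely many levels. The enumerative input consists of Bousseau's theorem on the scattering diagram of $\bP^2$~\cite{Bou1}, the $\chi$-independence theorem~\cite{MS}, their consequences in \cite{Bou2}, and the topological vertex formula.

\section{Definitions and notation}
\subsection{Parameters}
We fix $b$ with $\Re b>0$ and denote
\[
\bar b:=\frac1b,\quad c:=\frac{b+\bar b}2,\quad r:=e^{\pi ib^2/3},\quad \bar r:=e^{-\pi i\bar b^2/3},\quad q:=r^3,\quad \bar q:=\bar r^3,
\]
$q_k:=q^k-q^{-k}$ and $\omega:=e^{2\pi i/3}$. \df{F-duality} is the substitution $b\leftrightarrow\bar b$, $E\leftrightarrow\bar E$, so that $q\leftrightarrow1/\bar q$. Bars indicate dual objects and never complex conjugation, which is denoted by a star. Strips are horizontal and of finite width. The symbol $\ct$ stands for the constant term.

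\subsection{The quantum dilogarithm}
We use the functions
\begin{equation}\label{Phi}
\Phi_b(y):=\exp\int_{\R+i0}\frac{e^{-iyw}\,dw}{4w\sinh(bw/2)\sinh(\bar bw/2)},\quad s(y)=s_b(y):=\frac{\Phi_b(y)}{\Phi_b(0)}e^{-\pi iy^2/2},
\end{equation}
$S(y):=s_{\sqrt3b}(y/\sqrt3)$ and $\Gamma_b(x):=s(x+ic)$, see \cite{FKV} for their properties. One has $\Phi_b(0)=e^{\pi i(b^2+\bar b^2)/24}$ and
\[
s(y)s(-y)=1,\quad s_b(y)^*s_{b^*}(y^*)=1,\quad s(y-\tfrac{ib}2)=2\cosh(\pi by)s(y+\tfrac{ib}2).
\]
The poles of $s$ are $ic+inb+im\bar b$ with $n,m\ge0$, and $\Gamma_b(x)\sim1/(2\pi ix)$ at $0$. In any strip, $\Phi_b(y)\to1$ exponentially as $\Re y\to-\infty$. With a contour separating the upward and downward sequences of poles, the \df{Ramanujan integral} is
\begin{equation}\label{ram}
I(\alpha,\epsilon):=\int\frac{s(y-\alpha/2)}{s(y+\alpha/2)}e^{2\pi i\epsilon y}dy=\frac{\Gamma_b(\alpha/2+\epsilon)\Gamma_b(\alpha/2-\epsilon)}{\Gamma_b(\alpha)},\quad 2|\Im\epsilon|<-\Im\alpha.
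\end{equation}

\subsection{Three entire functions}
Let $|r|<1$. Up to the factors $r^{n^2}$, the polynomials $p_n(q,E)$ of \cite{KS} are given by $a_0=1$ and
\begin{equation}\label{rec}
a_{n+1}=Er^{2n+1}a_n+(1-q^{2n})(1-q^{2n-2})a_{n-2}.
\end{equation}
The three-step transfer matrices are $1+O(r^{2n})$, and they are invertible for $n\ge2$. Thus, any solution of \eqref{rec} for $n\ge2$ has limits along the residue classes modulo~3 and is determined by them. We define
\[
\ell_j(r,E):=\lim_{n\to\infty}a_{3n+j},\quad j\in\{0,1,2\}.
\]

\subsection{Generating series}\label{series}
Let $M_d$ be the moduli space of stable one-dimensional sheaves on $\bP^2$ of degree $d$ and Euler characteristic 1, and let
\[
\Omega_d(q):=(-q)^{-d^2-1}\sum_j\dim H^{2j}(M_d)q^{2j}=\Omega_d(1/q).
\]
These are the Nekrasov--Shatashvili specialisations of the sheaf-theoretic refined BPS invariants. With the Gopakumar--Vafa invariants $n^d_g$ of local $\bP^2$, we put
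\begin{gather*}
F(t,\hbar):=\sum_{d,w\ge1}\frac{\Omega_d(q^w)e^{-dwt}}{2w^2\sin(w\hbar/2)},\quad
Z(Q):=\exp\sum_{g\ge0}\sum_{d,w\ge1}\frac{n^d_g}w(-q_w^2)^{g-1}(-Q)^{dw},\\
L(Q)=\sum_{k\ge1}L_kQ^k:=\sum_{d,w\ge1}\frac{d\,\Omega_d(q^w)}{wq_w}(-Q)^{dw},
\end{gather*}
so that $\partial_tF=-iL(-e^{-t})$. By \cite{Bou2,MS}, see also \cite{GW}, $\Omega^\circ_d:=q_1\Omega_d/q_{3d}$ is a Laurent polynomial in $q^2$, and $\Omega_d(1)=n^d_0$. The latter numbers grow at most exponentially by genus zero mirror symmetry~\cite{CKYZ}. Thus, the coefficients of $\Omega_d$ and $\Omega_d^\circ$ are $O(C^d)$.

For $b>0$ and large $\Re\sigma$, we set $u:=e^{2\pi b\sigma}$, $t:=6\pi b\sigma$, $Q:=e^{-t}$. The \df{quantum mirror map}~\cite{ACDKV}
\begin{equation}\label{mirror}
2\pi b\sigma=\log E-\sum_{m\ge1}\frac{\ct(\op H^m)}{mE^m}
\end{equation}
defines $i\bar b$-periodic functions $E(\sigma)$ and $\kappa(\sigma):=-E(\sigma+i\bar b/2)$. The \df{quantum volume} and the \df{grand potential} are
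\begin{align*}
N(\sigma)&:=\frac92\sigma^2-\frac{b^2+\bar b^2}8+\frac3{2\pi i}\bigl(L(Q)+\bar L(\bar Q)\bigr),\\
J(\sigma)&:=3\pi b\sigma^3+\frac\pi4(2\bar b-b^3)\sigma+A(\hbar)+\frac1{2\pi}(t\partial_t+\hbar\partial_\hbar-1)F+\log\bar Z(\bar Q),
\end{align*}
where $A(\hbar):=\frac34A_c(\hbar/\pi)-\frac14A_c(3\hbar/\pi)$ and
\[
A_c(k):=\frac{2\zeta(3)}{\pi^2k}\Bigl(1-\frac{k^3}{16}\Bigr)+\frac{k^2}{\pi^2}\int_0^\infty\frac{x\log(1-e^{-2x})}{e^{kx}-1}dx.
\]
With $e^\mu=\kappa(\sigma)$ and $\mu_{\rm eff}=2\pi b\sigma$, $J$ is the function $\mathsf J(\mu)$ of \cite{GHM}. The individual terms of these series have poles at rational $b^2$. They cancel, and $N$, $J$ are defined for all $b>0$ by continuity, see Proposition~\ref{prod}.

\section{Formulation of the spectral problem}
In the position representation, the \df{Schr\"odinger equation} is
\begin{equation}\label{eq-x}
\Psi(x-ib)+q^{-1}e^{-2\pi bx}\Psi(x+ib)=(E-e^{2\pi bx})\Psi(x).
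\end{equation}
A \df{joint solution} is a solution of an equation and of its F-dual. The unitary map
\begin{equation}\label{FT}
G(y)=\int_\R\Psi(x)e^{-\pi i(x^2+2xy+y^2/2)}dx
\end{equation}
takes $\op x,\op p$ to $\op z\mp\op y/2$, where $\op z:=\frac i{2\pi}\partial_y$. With $G(y)=s(y)P(y)=S(y+ib)g(y)$, the Hamiltonian becomes
\begin{align}
(H_bG)(y)&=2\cosh(\pi b(y+\tfrac{ib}2))G(y+ib)+G(y-2ib)\notag\\
&=s(y)P(y+ib)+G(y-2ib)\label{H1}\\
&=S(y-ib)\bigl(g(y+ib)+g(y-2ib)\bigr).\label{H2}
\end{align}
The difference operators $H_b$ and $H_{\bar b}$ commute. With $X:=e^{2\pi by}$, equation \eqref{eq-x} reads
\begin{equation}\label{eq-P}
P(y+ib)+D(X)P(y-2ib)=EP(y),\quad D(X):=\frac{q^2}X\Bigl(1+\frac Xq\Bigr)\Bigl(1+\frac X{q^3}\Bigr).
\end{equation}
Following \cite{KM}, we define $\op H$ as the inverse of the injective operator
\[
\op\rho_b:=S(\op y+ib)K(\op z)S(\op y-ib)^{-1},\quad K(z):=(e^{2\pi bz}+e^{-4\pi bz})^{-1}.
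\]
Here $K(\op z)$ is the convolution with $k(y):=1/(6b\cosh(\pi\bar b(y+ib/2)/3))$. All three factors decay exponentially on $\R$, so that $\op\rho_b$ is a product of two Hilbert--Schmidt operators. It is holomorphic in $b$ in the trace norm, and $\op\rho_b^\dagger=\op\rho_{b^*}$. We denote $V(y):=S(y+ib)/S(y-ib)$.

Let $\cM$ be the space of meromorphic functions whose polar divisor is bounded by that of $s$. By \eqref{H1}, it is stable under $H_b$ and $H_{\bar b}$. Let $\cA\subset\cM$ consist of those $G$ for which $G/G_\pm$ has a finite limit as $\Re y\to\pm\infty$, uniformly in any strip, where
\[
G_\pm(y):=e^{\pm(\pi iy^2/6-2\pi cy/3)}.
\]
Equivalently, $e^{\pm\pi\bar by/3}g$ has such limits. The space $\cA$ is F-invariant and dense in $L^2(\R)$.

\begin{proposition}\label{comm}
A vector $G\in L^2(\R)$ satisfies $G=E\op\rho_bG$ if and only if $G\in\cA$ and $H_bG=EG$. The operators $\op\rho_b$ and $\op\rho_{\bar b}$ commute.
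\end{proposition}
\begin{proof}
Let $\Sigma$ be the strip $-\Re(c+2b)<\Im y<\Re(c+b)$. First, for $G\in\cM$,
\begin{equation}\label{uniq}
H_bG=0\ \text{ and }\ G=o(G_\pm e^{\pm2\pi\bar by/3})\text{ in }\Sigma\quad\Longrightarrow\quad G=0.
\end{equation}
Indeed, $g$ is holomorphic in $\Sigma$ and $3ib$-antiperiodic. Hence it is an odd Laurent series in $e^{\pi\bar by/3}$, and the bound excludes every term.

Next, let $G\in\cA$. The function $f:=G/S(\cdot-ib)$ is holomorphic for $|\Im y|<\Re c$ and decays there exponentially faster than $k$. By moving the contour, $g_1:=k*f$ extends to $\Sigma$, it satisfies $g_1(y+ib)+g_1(y-2ib)=f(y)$, and $e^{\pm\pi\bar by/3}g_1$ has limits by dominated convergence. The equation $H_bG_1=G$ continues $G_1:=\op\rho_bG$ to $\C$. Solving \eqref{H1} for $P_1(y+ib)$ when going up, and for $G_1(y-2ib)$ when going down, shows that $G_1\in\cM$. By \eqref{H2}, the limits persist in every strip. Thus, $\op\rho_b\cA\subset\cA$ and $H_b\op\rho_b=1$ on $\cA$. With \eqref{uniq}, this gives the ``if'' part.

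If $G=E\op\rho_bG$ in $L^2(\R)$, then $g=Ek*(Vg)$ with $Vg\in L^1(\R)$, so $g$ is bounded and holomorphic near $\R$. Each iteration of this equation widens the strip and improves the decay by fixed amounts, until $f=EVg$ has the properties used above. The same continuation then gives $G\in\cA$.

Finally, for $G\in\cA$, the function $G':=[\op\rho_b,\op\rho_{\bar b}]G\in\cA$ satisfies $H_bH_{\bar b}G'=0$. In the dual of \eqref{H2} the leading terms cancel, so that $H_{\bar b}G'$ obeys the bound in \eqref{uniq}. Hence $H_{\bar b}G'=0$, and $G'=0$ by the dual of \eqref{uniq}.
\end{proof}

\section{Solution for non-real values of Planck's constant}
In this section $\Im b>0$, and $E$, $\bar E$ are independent. The case $\Im b<0$ follows by F-duality.

\subsection{The quantisation condition}
\begin{proposition}\label{qc}
The joint solutions $G\in\cM$ belong to $\cA$ and form a space of dimension at most one. It is non-zero if and only if there is $\lambda\in\C$ such that
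\begin{equation}\label{QC}
\sum_{m=0}^2\omega^{jm}\ell_m(\bar r,\bar E)=\lambda\,\ell_j(r,E),\quad j\in\{0,1,2\}.
\end{equation}
\end{proposition}
\begin{proof}
With $P(ic+\tau)=e^{\pi i\tau^2/3}Y(\tau)$ and $\xi:=e^{2\pi b\tau/3}$, the two equations become
\begin{align}
Y(\tau+ib)&=Er\xi Y(\tau)+(1-\xi^3)(1-q^{-2}\xi^3)Y(\tau-2ib),\label{Y1}\\
Y(\tau+i\bar b)&=\bar E\bar r^{-1}\bar\xi Y(\tau)+(1-\bar\xi^3)(1-\bar q^2\bar\xi^3)Y(\tau-2i\bar b).\label{Y2}
\end{align}
For small $\delta$, $Y$ is holomorphic in the sector $|\xi|,|\bar\xi|<\delta$, which contains the left end of every strip. The transfer matrices for the steps $3ib$ and $-3i\bar b$ are $1+O(\xi)$ and $1+O(\bar\xi)$. Hence $Y$ is bounded in the sector, and $Y(\tau+3inb-3im\bar b)$ converges, as $n,m\to\infty$, to an entire elliptic function, that is a constant $Y_\infty$. Moreover,
\[
|Y-Y_\infty|\le C(|\xi|+|\bar\xi|)\sup|Y|,
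\]
so that $Y_\infty=0$ implies $Y=0$. The function $e^{\pi i\tau^2/3}P(ic+\tau)$ satisfies the same equations with $\xi,\bar\xi,r,\bar r$ inverted, and it has a limit on the right. This proves the first statement.

We now construct the solution with $Y_\infty=1$. Equation \eqref{Y1} has a power series solution $f(\xi)=1+\cdots$. It converges near $0$ because its coefficients obey a recurrence with bounded coefficients, and \eqref{Y1} continues it with at most simple poles at $\xi^3=q^{-2n}$, $n\ge1$. By \eqref{rec}, the series $h(\xi):=\sum a_n\xi^n/(q^2;q^2)_n$ satisfies
\[
(1-\xi^3)h(\xi)=Er\xi h(r^2\xi)+h(r^6\xi).
\]
Let $\bar h$ be this series with $(r,E)$ replaced by $(\bar r,\bar E)$. Then $\bar f(\bar\xi):=(\bar\xi^3;\bar q^2)_\infty\bar h(\bar\xi)$ is an entire solution of \eqref{Y2}, and, by Abel's theorem, $\bar f(\omega^j)$ is the left hand side of \eqref{QC}. The required joint solution is
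\[
Y(\tau)=\frac13\sum_{j,m=0}^2\omega^{jm}f(\omega^{-m}\xi)\bar f(\omega^{-j}\bar\xi).
\]
It has at most simple poles at $\tau=-inb+im\bar b$, $n\ge1$. Those with $m<0$ are compensated by zeros of $s$, so $G\in\cM$ if and only if those with $m\ge0$ are absent. The last coefficient of \eqref{Y2} vanishes for $m=0,1$, which reduces the question to $m=0$. By \eqref{Y1}, these poles are absent if and only if the sequence $Y(inb)$ satisfies \eqref{rec} also for $n=0,1$, that is $Y(inb)=\lambda a_n$. The three limits of $Y(inb)$ are $\bar f(\omega^j)$, so this is equivalent to \eqref{QC}.
\end{proof}

\subsection{Square integrable solutions}
We recall some notation of \cite{KS}. Let $z:=e^{-2\pi bx}$ and
\[
\psi_0:=e^{-\pi ix^2/2+\pi cx},\quad\psi_1:=e^{\pi ix^2-2\pi cx},\quad\psi_2:=e^{-2\pi ix^2-2\pi cx}.
\]
The space $F_{q,E}$ consists of the holomorphic solutions on $\C_{\ne0}$ of
\[
h(z/q^2)+(qz)^3h(zq^2)=(1-Ez)h(z).
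\]
It contains a unique entire function $\phi$ with $\phi(0)=1$, and likewise $\bar\phi\in F_{\bar q,\bar E}$. The function $\psi_2h(z)$ solves \eqref{eq-x} if and only if $h$ solves this equation; for $\psi_1h(z)$, one replaces $q$ by $1/q$. The \df{Wronskian} and the \df{adjoint function} are
\[
[f,h](z):=f(z/q^2)h(z)-h(z/q^2)f(z),\qquad\tilde h:=h/[\phi,h].
\]
As $\phi(0)\neq0$, the functions $\phi(z)$ and $\phi(z/q^2)$ have no common zeros. In particular, $[\phi,h]=0$ only if $h\in\C\phi$. We also note that $F_{1/q,E}=0$: the Laurent coefficients of its elements tend to zero as $n\to+\infty$ and satisfy $|h_{n-3}|\le C|q|^{2n}(|h_{n-1}|+|h_n|)$, which forces them to vanish.

Define the commuting difference operators
\begin{align*}
(D_h\Psi)(x)&:=h(z/q^2)\Psi(x)+q^{-1}z^2h(z)\Psi(x+ib),\\
(\bar D_{\bar h}\Psi)(x)&:=\bar h(\bar z/\bar q^2)\Psi(x)+\bar z\bar h(\bar z)\Psi(x-i\bar b),
\end{align*}
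so that $D_h(\psi_2f)=\psi_2[h,f]$ and $\bar D_{\bar h}(\psi_1\bar f)=\psi_1[\bar h,\bar f]$. Let $\Psi$ be an entire joint solution, $h\in F_{q,E}$ and $\bar h\in F_{\bar q,\bar E}$. Then $D_h\Psi$ still solves the dual equation, and $D_h\Psi/\psi_1$ is $ib$-periodic by \eqref{eq-x}. Together with the dual statement, this gives
\begin{equation}\label{Dh}
D_h\Psi\in\psi_1F_{\bar q,\bar E},\qquad\bar D_{\bar h}\Psi\in\psi_2F_{q,E}.
\end{equation}

\begin{proposition}\label{L2}
An entire joint solution $\Psi$ is square integrable on $\R$ if and only if $\Theta:=D_\phi\bar D_{\bar\phi}\Psi$ vanishes. The map \eqref{FT} is a bijection between such solutions and the joint solutions in $\cM$.
\end{proposition}
\begin{proof}
Iterating \eqref{eq-x} as in the proof of \cite[Theorem~1]{KS}, we obtain
\[
\Psi(x-inb)=\frac{\psi_1(x-inb)}{\psi_1(x)}(D^{(n)}\Psi)(x),
\]
where the first order operators $D^{(n)}$ have $i\bar b$-periodic coefficients converging locally uniformly to those of $D_\phi$. (The transfer matrix is an idempotent plus $O(z)$.) The dual statement holds as well. Any point far to the right in a given strip has the form $x=x_0-inb+im\bar b$ with bounded $x_0$ and $n\asymp m\asymp\Re x$, and
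\[
\Psi(x)=\frac{\psi_1(x)}{\psi_1(x_0)}\,e^{6\pi m\bar bx_0}\bar q^{-3m^2}\bigl(\Theta(x_0)+o(1)\bigr).
\]
If $\Theta\not\equiv0$, its $L^2$-norms on unit segments in a compact set are bounded below, so $\Psi\notin L^2(\R)$.

Let $\Theta\equiv0$. The $2\times2$ array of initial data at $x_0$ is then annihilated by the tensor product of two nowhere vanishing covectors. Hence it is a sum of two bounded arrays, one proportional to the data of $\psi_2\phi$ in the direction $ib$, the other to those of $\psi_1\bar\phi$ in the direction $i\bar b$. Propagating them separately gives $\Psi=O(|\psi_2|+|\psi_1|)$ at the right end of any strip. At the left end, $\Psi=O(\psi_0)$, because $\varphi:=\Psi/\psi_0$ satisfies
\[
\varphi(x-ib)-\varphi(x+ib)=i(E-e^{2\pi bx})e^{\pi bx}\varphi(x)
\]
and the dual equation, with coefficients summable along $x_0+inb$ and $x_0-im\bar b$. Thus, $\Psi\in L^2(\R)$.

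By bending the contour in \eqref{FT} upwards on the left and downwards on the right, we see that $G$ is holomorphic for $\Im y<\Re c$ and that it is a joint solution for $\Im y\ll0$. Then \eqref{H1} continues it to an element of $\cM$. Conversely, a joint solution $G\in\cM$ lies in $\cA$. In the inverse transform, we move the contour to $\Im y=-M$, except for its far right end which we move to $\Im y=M$. No poles are crossed, and the rate of exponential decay grows without bound with $M$. Hence $\Psi$ is an entire joint solution.
\end{proof}

\subsection{The Ansatz of Kashaev and Sergeev}
Let $\zeta\in\C$. By \cite[Corollary~1 and Proposition~3]{KS}, there is a non-zero $h\in F_{q,E}$, unique up to a factor, which vanishes for $x\in ic-\zeta+ib\Z+i\bar b\Z$, and similarly $\bar h\in F_{\bar q,\bar E}$. The Ansatz of \cite{KS} is
\begin{equation}\label{ans}
\Psi(x)=\psi_1(x)\tilde h(z)\bar\phi(\bar z)+\Xi'\psi_2(x)\phi(z)\tilde{\bar h}(\bar z),\quad\Xi'\in\C,
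\end{equation}
and the Requirements (I) and (II) of that paper ask for the cancellation of its poles.

\begin{theorem}\label{thm1}
Let $\Re b>0$, $\Im b>0$ and $E,\bar E,\zeta\in\C$. The following are equivalent:
\begin{enumerate}
\item[(a)] equation \eqref{eq-x} has a non-zero entire joint solution in $L^2(\R)$;
\item[(b)] $\op\rho_b$ and $\op\rho_{\bar b}$ have a common eigenvector with eigenvalues $1/E$ and $1/\bar E$;
\item[(c)] condition \eqref{QC} holds;
\item[(d)] the function \eqref{ans} is entire for some $\Xi'$.
\end{enumerate}
The functions in {\rm(a), (b), (d)} are unique and coincide up to factors. In particular, the eigenvalues and the eigenvectors are independent of $\zeta$. Every point $E$ of the spectrum of $\op H$ occurs in this way. If $|b|=1$, then $\op H$ is normal, $\bar E=E^*$, the spectrum is simple, and the entire functions \eqref{ans} give an orthogonal basis of $L^2(\R)$.
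\end{theorem}
\begin{proof}
Propositions~\ref{comm}--\ref{L2} give the equivalence of (a), (b), (c) and the uniqueness.

The function \eqref{ans} is a joint solution. Its first term is killed by $\bar D_{\bar\phi}$ and its second by $D_\phi$. Thus $\Theta=0$, while $D_\phi\Psi=\psi_1\bar\phi\ne0$. So (d) implies (a).

Assume (a). As $\Theta=0$, \eqref{Dh} gives $D_\phi\Psi=c_1\psi_1\bar\phi$ and $\bar D_{\bar\phi}\Psi=c_2\psi_2\phi$ with constants $c_1,c_2$. If $c_2=0$, then $\Psi/(\psi_1\bar\phi)\in F_{1/q,E}=0$. Hence $c_2\ne0$, and dually $c_1\ne0$. Define $\bar h\in F_{\bar q,\bar E}$ by $D_h\Psi=\psi_1\bar h$. It vanishes on the same shifted lattice as $h$. The identity $hD_\phi-\phi D_h=[\phi,h]$ yields
\[
[\phi,h]\Psi=\psi_1(c_1h\bar\phi-\phi\bar h).
\]
Applying $\bar D_{\bar\phi}$, we get $c_2\psi_2[\phi,h]=-\psi_1[\bar\phi,\bar h]$. Therefore $\bar h\ne0$, and $\Psi/c_1$ is of the form \eqref{ans} with $\Xi'=c_2/c_1$.

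Each eigenspace of $\op\rho_b$ is finite dimensional and stable under $\op\rho_{\bar b}$, so it contains a common eigenvector. If $|b|=1$, then $\op\rho_{\bar b}=\op\rho_b^\dagger$, and we apply the spectral theorem for compact normal operators.
\end{proof}

\section{Power series solutions and enumerative invariants}
From now on $b>0$. Unless stated otherwise, $b^2$ is a quadratic irrational, so that $|q_k|\ge1/(Ck)$ for $k\ge1$, and dually. This restriction will be removed by continuity. Summation of the residues in \eqref{Phi} gives
\[
\Phi_b(y)=\ee(X)\bar\ee(\bar X)\quad(\Re y<0),\qquad\ee(X):=\exp\sum_{k\ge1}\frac{(-X)^k}{kq_k}.
\]

\subsection{The Floquet solution}
In the domain $|X|+|X|^{-1}<|E|^3/20$, the equation
\[
\nu(X)=1-\frac{D(X)}{E^3\nu(X/q^2)\nu(X/q^4)}
\]
has a holomorphic solution with $|\nu-1|\le1/4$, by the contraction principle. If $\mathsf T$ is the shift by $ib$, the operator in \eqref{eq-P} factorises as
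\begin{equation}\label{fact}
\mathsf T+D\mathsf T^{-2}-E=\Bigl(1-E(1-\nu)\mathsf T^{-1}-\frac D{E\nu(X/q^4)}\mathsf T^{-2}\Bigr)(\mathsf T-E\nu).
\end{equation}
Since $\ct$ is a trace, $\ct\log$ is additive on series of the form $1+O(1/E)$. The shift-free part of $\op H^m$ is unchanged by conjugation with $s$. Hence the right hand side of \eqref{mirror} is $\log E+\ct\log\nu$. For $E=E(\sigma)$, we can therefore solve
\[
u\gamma(q^2X)=E\nu(X)\gamma(X)
\]
by dividing the Laurent coefficients of $\log\nu$ by $q^{2k}-1$. The function $\gamma=1+O(Q)$ is holomorphic and non-zero for small $|Q|(|X|+|X|^{-1})$, and $e^{-2\pi i\sigma y}\gamma(X)$ solves \eqref{eq-P}. The coefficients of $\gamma$ are rational in $q$, and we let the star act on them by $q\mapsto1/q$. We normalise $\gamma$ by $\ct(\gamma\gamma^*)=1$ and denote
\[
\gamma\gamma^*=\sum_kc_kX^k,\quad\gamma^+:=\ee(X)\gamma=\sum_k\gamma^+_kX^k,\quad\gamma^-:=\frac\gamma{\ee(1/X)}=\sum_k\gamma_k^-X^k.
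\]

\subsection{A wall-crossing identity}
Define operators by $\op TX^k=Q^kq^{-3k^2}X^k$ and $\op QX^k=Qq^{-6k}X^k$, and let $X_n:=\op T^{-n}X\op T^n=q^{3n}X\op Q^{-n}$. We say that $X^l\op Q^k$ has \df{class} $(l,k)$. We state the main theorem of \cite{Bou1} after applying the Lie algebra map $z^{(-l,-k)}\mapsto-(-q)^{-3lk}(-X)^l(-\op Q)^k$, $(uv)^{1/2}\mapsto q$.

In the plane region $y>-x^2/2$, draw from each point $(n,-n^2/2)$, $n\in\Z$, two \df{initial rays} in the directions $\pm(1,-n)$, carrying the elements $\ee(X_n^{\pm1})$. Add outgoing rays at the intersection points so that the ordered product of the elements around any point becomes trivial. A ray of class $(l,k)$ has direction $(l,k)$. Then, to any given order and for large $y$, the vertical rays carry the elements
\[
\exp\sum_{w\ge1}\frac{\Omega_{d,\chi}(q^w)}{wq_w}(-\op Q)^{dw}\quad\text{at}\quad x=\frac\chi d-\frac32,\qquad d\ge1,\ \chi\in\Z.
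\]
Here $\Omega_{d,\chi}$ is defined like $\Omega_d$ from the intersection cohomology of the moduli space of semistable sheaves with Euler characteristic $\chi$. By \cite{MS}, $\Omega_{d,\chi}=\Omega_d$. Thus, the vertical rays over a half-open unit interval give $e^{L(\op Q)}$. Crossing a ray from its left to its right multiplies by its element on the left. This agrees with the first scattering, $[X^{-1},X_{-1}]/q_1^2=L_1\op Q$.

\begin{proposition}
There is $\op g$, the exponential of a formal series of terms of classes $(l,k)$ with $k\ge\max(1,|l|)$, such that
\begin{equation}\label{wc}
\op g\,\ee(1/X)\,\op T\,\ee(X)=e^{L(\op Q)}\,\op T\op g.
\end{equation}
\end{proposition}
\begin{proof}
The order $k+lx$ of a ray is non-negative, non-decreasing along the ray and additive under scattering. A ray entering the region $n-1<x<n$ therefore has $k+lx\ge0$ at both $x=n-1$ and $x=n$, and so does every ray created there. An initial ray acquires the order $1/2$ before its first collision, so only finitely many rays of bounded order meet this region.

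Let $\op g$ and $\op g'$ be the ordered products along the vertical lines $x=-0$ and $x=+0$, starting just above the initial rays. They involve only classes with $k\ge1$, and with $l\le k$ and $l\ge-k$ respectively. They differ by the contribution of the vertical rays at $x=0$, so both bounds hold for $\op g$. The diagram is invariant under $(x,y)\mapsto(x-1,y+x-1/2)$ combined with conjugation by $\op T$. Consistency around the region $-1<x<0$ now gives
$\op g\,\ee(X^{-1})\ee(X_{-1})=e^{L(\op Q)}\op T\op g\op T^{-1}$.
\end{proof}

\begin{proposition}
One has $\op T\gamma^+=e^{L(Q)}\gamma^-$. Consequently, $w_k:=\gamma_k^+\gamma_{-k}^{+*}=\gamma_k^-\gamma_{-k}^{-*}$, $\sum w_k=1$, and
\begin{equation}\label{sums}
Q\partial_QL=\sum_kkw_k,\qquad q\partial_qL=-3\sum_kk^2w_k-\sum_{k\ne0}(-1)^kc_k\frac{q^k+q^{-k}}{q_k^2}.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq-P} and $\ee(X/q)=(1+X)\ee(qX)$, the coefficients of both $\op T\gamma^+$ and $\gamma^-$ satisfy
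\[
(q^{2k}-E/u)f_k+q^{2k+1}f_{k+1}+Qq^{2-4k}f_{k-1}=0,\qquad f_k=O(Q^{\max(k,0)}).
\]
Here $E/u=1+O(Q)$. For $k\ne0$, this expresses $Q^{-k/2}f_k$ through its neighbours with coefficients $O(Q^{1/2})$, so a solution is determined by $f_0$. Hence $\op T\gamma^+=\lambda\gamma^-$ with $\lambda=1+O(Q)$. By \eqref{wc}, $\op g\gamma$ is an eigenvector of the diagonal operator $e^{L(\op Q)}\op T$ with eigenvalue $\lambda$. Its constant term is non-zero, so $\lambda=e^{L(Q)}$.

We have $L^*=-L$ and $\gamma^\pm\gamma^{\pm*}=\gamma\gamma^*$. To obtain \eqref{sums}, differentiate $e^L\gamma^-_k=Q^kq^{-3k^2}\gamma_k^+$, multiply by $e^{-L}\gamma^{-*}_{-k}=Q^{-k}q^{3k^2}\gamma^{+*}_{-k}$ and sum over $k$. The derivatives of $\gamma$ cancel.
\end{proof}

\subsection{A product formula}
Let $Z_0(Q):=\exp(-3\sum_kL_kQ^k/q_{3k})$, and let $J_0$ be obtained from $J$ by omitting $A(\hbar)$ and replacing $Z$ with $Z_0$. One checks directly that
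\begin{equation}\label{JN}
J_0(\sigma+i\bar b/2)-J_0(\sigma-i\bar b/2)=2\pi iN(\sigma).
\end{equation}
We define
\[
\Xi_0(\sigma):=e^{J_0(\sigma)}\prod_{\pm}\prod_{j\in\frac12+\Z_{\ge0}}\bigl(1+e^{\pm2\pi iN(\sigma\pm ij\bar b)}\bigr).
\]

\begin{proposition}\label{prod}
The functions $N$, $J_0$, $J$ extend smoothly to all $b>0$ and are holomorphic for $\Re\sigma>\sigma_0$, with $\sigma_0$ locally uniform in $b$. In this domain,
\begin{equation}\label{ImN}
\pm\Im N(\sigma)\ge8\Re\sigma\,|\Im\sigma|\quad\text{if}\ \pm\Im\sigma\ge0,\qquad\sum_{n\in\Z}e^{J(\sigma+in\bar b)}=e^{A(\hbar)}\Xi_0(\sigma).
\end{equation}
\end{proposition}
\begin{proof}
By taking residues at $w\in b\Z_{>0}\cup\bar b\Z_{>0}$, the non-polynomial parts of $N$ and $J_0$ are respectively
\begin{gather}
-\frac1{2\pi i}\sum_d\oint\frac{3d\,\Omega_d(e^{2\pi icw})e^{-6\pi d\sigma w}}{4w\sin(\pi bw)\sin(\pi\bar bw)}dw,\notag\\
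\frac1{2\pi i}\sum_{d,\pm}\oint\frac{\pi\sin(3\pi dbw)\,\Omega_d^\circ(e^{\pi i(b\pm\bar b)w})e^{-6\pi d\sigma w}}{8w\sin^2(\pi bw)\sin^2(\pi\bar bw)}dw.\label{Jint}
\end{gather}
Here the contour encircles the half-line $w>\min(b,\bar b)/2$, and we take it at the distance $d^{-2}(1+|\Im\sigma|)^{-1}$ above and below. The bounds of Subsection~\ref{series} show that, for all $b>0$, these sums are $O((1+|\Im\sigma|)^me^{-\delta\Re\sigma})$ with $\delta>0$ and $m=1,2$ respectively. Derivatives in $b$ only increase $m$. As $N$ is real on the real axis, the inequality follows, with the help of Cauchy's estimate if $|\Im\sigma|\le1$.

The monomials $X^l\op Q^k$ act on the charge zero infinite wedge space built on $X^j$, $j\in\frac12+\Z$, with the vacuum eigenvalue $-Q^k/q_{3k}$ for $\op Q^k$. Commutators are preserved unless the two classes add up to zero. The topological vertex formula reads
\[
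Z(Q)=\Tr\bigl(\ee(1/X)\,\op T\,\ee(X)\bigr)^3.
\]
See \cite[Sections 1--2]{Kon} for both facts, with our $q^{-2}$ in place of $q$. The classes in the proof of \eqref{wc} lie in a strictly convex cone, so \eqref{wc} holds in this representation. The matrix elements of $\ee(1/X)\op T\ee(X)$ and $\op g^{\pm1}$ between partitions of $m$ and $m'$ are $O(Q^{\max(m,m')})$ and $O(Q^{|m-m'|})$. Hence the trace is invariant under conjugation by $\op g$, and
\begin{equation}\label{ZZ}
Z=Z_0\sum_{\mathcal P,\mathcal H}\prod_{j\in\mathcal P}\Lambda_j\prod_{j\in\mathcal H}\Lambda_{-j}^{-1},\qquad\Lambda_j:=Q^{3j}q^{-9j^2}e^{3L(Qq^{-6j})},
\end{equation}
where $\mathcal P,\mathcal H\subset\frac12+\Z_{\ge0}$ are finite and $|\mathcal P|=|\mathcal H|$.

Up to a factor independent of $j$, $e^{2\pi iN(\sigma+ij\bar b)}$ equals $\bar\Lambda_j$. Expand the absolutely convergent product $\Xi_0$ as a sum over all pairs $(\mathcal P,\mathcal H)$. By \eqref{ZZ}, the terms with $|\mathcal P|=|\mathcal H|$ add up to $e^{J(\sigma)-A}$, which also gives the extension of $J$. By \eqref{JN}, those with $|\mathcal P|-|\mathcal H|=n$ add up to $e^{J(\sigma+in\bar b)-A}$.
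\end{proof}

\begin{remark}
The cancellation of poles was found in \cite{HMMO}; for resummations by integrals, compare \cite{Hat}. Relations between $Z$ and $F$ of the type \eqref{ZZ} appear in \cite{SWH} and, in Gromov--Witten theory, in \cite{BFGW}.
\end{remark}

\section{The quantisation condition for real values of Planck's constant}
Conjugation by the unitary operator
\[
\op R:=e^{\pi i\op y^2/2}e^{3\pi i\op z^2}e^{\pi i\op y^2/2}
\]
permutes cyclically $\op x$, $\op p$ and $-\op x-\op p$. It has the eigenvalue $e^{\pi i/3}$ on $e^{-\pi y^2/(2\sqrt3)}$, so $\op R^3=-1$. If $b<1$, then $b<c$, and $\cA$ is contained in the domains of the three terms of \eqref{ham}. Their sum then has a basis of eigenvectors, and its closure is $\op\rho_b^{-1}$. Thus, $\op R$ commutes with $\op\rho_b$ for $b<1$, and for all $b$ by analyticity.

Let $G_n$ be an orthonormal basis of joint eigenvectors, with $0<E_0\le E_1\le\cdots$. By compactness, both $E_n$ and $\bar E_n$ tend to infinity.

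\begin{proposition}\label{wzh}
For all large $n$, there is a real $\sigma_n$ with $E_n=E(\sigma_n)$, $\bar E_n=\bar E(\sigma_n)$ and $N(\sigma_n)\in\frac12+\Z$. Every large solution of the last condition occurs exactly once.
\end{proposition}
\begin{proof}
{\bf The first pole}. A joint eigenvector has $P(ic)\ne0$. Otherwise, since $D(-q)=D(-q^3)=0$, equation \eqref{eq-P} and its dual would make $P$ vanish at all poles of $s$, and $G$ would be entire. By Proposition~\ref{comm}, the shift by $2i\bar b$ preserves the finite dimensional space of entire eigenvectors of $\op\rho_b$ with eigenvalue $1/E$, and it improves their decay. An eigenvector of this shift would be a quasi-periodic entire function decaying faster than any exponential in a period strip, which is impossible. Hence the joint eigenspaces are lines, and $\op RG=\lambda G$ with $\lambda^3=-1$.

{\bf The limit $\Im y\to+\infty$}. Let $E=E(\sigma)$ and $\bar E=\bar E(\sigma')$ be large, and $|\Re y|\le2\sigma$. By \eqref{fact}, $P_1:=(\mathsf T-E\nu)P$ satisfies a second order recurrence with coefficients $O(1)$ and $O(u)$, so $P_1=O((u/2)^{\Im y/b})$. For $\Pi:=e^{2\pi i\sigma y}P/\gamma$, we have
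\[
\Pi(y+ib)-\Pi(y)=\frac{e^{2\pi i\sigma y}P_1(y)}{u\gamma(q^2X)}.
\]
Hence $\Pi=\Pi_\infty+o(1)$ with an $ib$-periodic holomorphic function $\Pi_\infty$. As $P_1$ vanishes on $ic+ib\Z_{\ge0}$, we have $\Pi_\infty(ic)=\Pi(ic)\ne0$. Comparison of the growth of $P$ with the dual statement gives $\sigma=\sigma'$. The functions $\Pi_\infty/\bar\gamma$ and $\bar\Pi_\infty/\gamma$ have incommensurable periods and their difference tends to zero, so both equal one constant. After rescaling,
\begin{equation}\label{asP}
P(y)=e^{-2\pi i\sigma y}\bigl(\gamma(X)\bar\gamma(\bar X)+o(1)\bigr),\qquad|\Re y|\le2\sigma.
\end{equation}

{\bf The eigenvalue of $\op R$}. With $\cF:=e^{\pi iy^2/2}G=\Phi_bP/\Phi_b(0)$, the equation $\op RG=\lambda G$ reads
\begin{equation}\label{RG}
\lambda\frac{\Phi_b(0)P(y)}{\Phi_b(-y)}=\frac{e^{\pi i/4}}{\sqrt3}\int_\R e^{-\pi i(y-y')^2/3}\cF(y')dy'.
\end{equation}
Take $y=3\sigma/2+i\eta$ and write $y'=\xi'+i\eta'$. The kernel has the absolute value $e^{2\pi(3\sigma/2-\xi')(\eta-\eta')/3}$. For $\xi'\le-2\sigma$ and $\eta'\ge0$, the recurrence
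\[
(1+qX)\cF(y+ib)=E\cF(y)-q^2X^{-1}\cF(y-2ib),
\]
started from the strip $-3b\le\eta'\le0$, gives
\[
\cF(y')=O\bigl(e^{2\pi c\xi'/3}e^{\eta'(2\pi\max(\sigma,|\xi'|/3)+C)}\bigr),
\]
where $C$ depends only on $b$. For large $\sigma$, we can thus turn the half-line $]-\infty,-2\sigma]$ into a vertical one. We do it for $\eta=0$ and continue analytically to $\eta>0$. We then deform the contour to the broken line through $-2\sigma+i\infty$, $-2\sigma+i\eta$, $-\sigma+i\eta$, $-\sigma$, $+\infty$.

The last piece contributes $O(e^{5\pi\sigma\eta/3})=o(e^{2\pi\sigma\eta})$. On the rest, \eqref{asP} applies. With $w:=y'-y+3\sigma$, the integrand is
\[
\Phi_b(0)^{-1}e^{3\pi i\sigma^2-2\pi i\sigma y}e^{-\pi iw^2/3}\bigl(\gamma^+\bar\gamma^++o(1)\bigr),
\]
and $w$ runs over an increasing part of a fixed contour on which $e^{-\pi iw^2/3}$ is integrable. Termwise integration replaces $\gamma^+$ by $\op T\gamma^+=e^L\gamma^-$, and dually. The left hand side of \eqref{RG} is $\lambda\Phi_b(0)e^{-2\pi i\sigma y}(\gamma^-\bar\gamma^-+o(1))$. Therefore
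\[
\lambda=\Phi_b(0)^{-2}e^{3\pi i\sigma^2+L+\bar L}=e^{2\pi iN(\sigma)/3},
\]
and $N(\sigma)\in\frac12+\Z$.

{\bf Counting}. No large solution occurs twice, as the joint eigenspaces are lines. The operator $\op\rho_b$ is unitarily equivalent to $V(\op y)^{1/2}K(\op z)V(\op y)^{1/2}$. As $p\to+0$, Araki's inequality~\cite{Ara} gives
\[
\sum_nE_n^{-p}\ge\Tr V^{p/2}K^pV^{p/2}=\int V^p\int K^p=\frac9{4\pi^2b^2p^2}+O(1).
\]
The sum of $E(\sigma)^{-p}$ over all large solutions is $\int E^{-p}dN+O(1)$, which has the same asymptotics. So only finitely many solutions are missing.
\end{proof}

\section{Characteristic functions of the eigenvectors}
\subsection{A system of difference equations}
For $a=(a_1,a_2,a_3)$ with zero sum, denote
\[
\op W(a):=e^{2\pi i(a_1\op p-a_2\op x)},\quad\alpha_j:=a_{j+1}-a_{j+2},\quad\alpha:=\alpha_3,\quad\epsilon:=(a_1+a_2)/2,
\]
with indices modulo 3. Conjugation by $\op R$ permutes the $a_j$ cyclically. The terms of \eqref{ham} are $\op W(ib\delta_j)$, where $\delta_1=(0,1,-1)$, $\delta_2=(-1,0,1)$, $\delta_3=(1,-1,0)$. Let $\Lambda$ be the lattice generated by the $\delta_j$, and $\cC:=\{0<a_2<a_1<1\}$. With $G^*(y):=G(y^*)^*$, the \df{characteristic function}
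\begin{equation}\label{chin}
\chi_n(a):=\langle G_n|\op W(a)|G_n\rangle=\int G_n(y-\tfrac\alpha2)G_n^*(y+\tfrac\alpha2)e^{2\pi i\epsilon y}dy
\end{equation}
extends holomorphically to the convex domain
\[
\cT:=\{\Re a\in\cC,\ \Im\alpha+6|\Im\epsilon|<4c\}.
\]
Indeed, $G_n\in\cA$, and the two sequences of poles lie on different vertical lines. Deep inside $\cT$, the Schr\"odinger equations for the two factors and shifts of the contour give
\begin{equation}\label{sys}
(\cD_\pm\chi_n)(a):=\sum_{j=1}^3e^{\pm\pi ba_j}\chi_n(a+ib\delta_j)=E_n\chi_n(a),
\end{equation}
together with the dual system.

\subsection{Three solutions}
Write $\gamma(Xe^{-\pi b\alpha})\gamma^*(Xe^{\pi b\alpha})=\sum c_k(\alpha)X^k$. Substituting $se^{-2\pi i\sigma y}\gamma\bar\gamma$ for $G_n$ in \eqref{chin} and integrating termwise, we obtain
\begin{equation}\label{chi3}
\chi^{(3)}(a;\sigma):=e^{2\pi i\sigma\alpha}I(\alpha,\epsilon)B(Q)\bar B(\bar Q),\quad B:=\sum_kc_k(\alpha)\frac{I(\alpha,\epsilon-ikb)}{I(\alpha,\epsilon)}.
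\end{equation}
By \eqref{ram}, the last ratio is
\[
\prod_{m=1}^k\frac{\sinh\pi b(a_1-i(m-1)b)}{\sinh\pi b(imb-a_2)}
\]
for $k\ge0$, and the same with $a_1\leftrightarrow-a_2$ for $-k$. In particular, $B=\sum_mB_m(a)Q^m$ is $i\bar b\Lambda$-periodic, and $B=1$ at $a=0$.

The points $q^{2m}$, $0\le m\le k$, are $1/(Ck)$-separated. Hence the product of the denominators, the smallest one omitted, is at least $C^{-k}$. For real $a$, the smallest one is at least $1/(Ck)$. As $c_k(\alpha)=O((CQ)^{|k|})$, the series $B$ converges for $Q$ in a fixed disc whenever $0<|\Re a_j|<2$, and it is smooth in real $a$ near $0$.

Each order of \eqref{chi3} in $Q,\bar Q$ is a convergent integral for $\Im\alpha\ll0$, so the derivation of \eqref{sys} applies order by order. Thus, $\chi^{(3)}$ and its cyclic images $\chi^{(1)},\chi^{(2)}$ solve \eqref{sys} and its dual with eigenvalues $E(\sigma)$, $\bar E(\sigma)$. We set $\chi:=\chi^{(1)}+\chi^{(2)}+\chi^{(3)}$, and we let $\cJ(a;\sigma)$ be the sum of the cyclic images of
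\[
e^{2\pi i\sigma\alpha}I(\alpha,\epsilon)B(-Q)\sum_{m\ge0}\frac{\pi\bar B_m(a)\bar Q^m}{\sin\pi\bar b(i\alpha-3m\bar b)}.
\]
The last sum multiplied by $e^{\pi\bar b\alpha}$ is $ib\Lambda$-periodic. Therefore
\begin{equation}\label{calJ}
\cD_+\cJ=-\kappa(\sigma)\cJ,\qquad\cJ(a;\sigma+i\bar b/2)-\cJ(a;\sigma-i\bar b/2)=2\pi i\chi(a;\sigma).
\end{equation}

\begin{proposition}\label{lim}
As $a\to0$ along a ray in $\cC$, one has $\chi\to N'(\sigma)$ and $\cJ\to J_0'(\sigma)$.
\end{proposition}
\begin{proof}
By the smoothness of $B$, the expansions along the ray can be computed order by order in $Q,\bar Q$. Each order of $\chi^{(3)}$ vanishes for $\alpha=0$, and its only singularities near $a=0$ are simple poles at $a_1=0$ and $a_2=0$. They come from the constant terms in the left and right tails of the integrand, where the wave function is $\gamma^\pm\bar\gamma^\pm$ times a Gaussian. Since $w_k$ is the same for both signs,
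\[
\chi^{(3)}=2\pi i\alpha\Bigl(\frac{M(\alpha)}{4\pi^2a_1a_2}+\mathcal R(a)\Bigr),\quad M(\alpha):=\sum_{k,m}w_k\bar w_me^{2\pi i\alpha(\sigma+ikb+im\bar b)},
\]
with regular $\mathcal R$. The cyclic sums of $\alpha^l/(a_1a_2)$ for $l=0,1,2$ are $0,0,-9$. By \eqref{sums},
\[
\chi\to\frac{9M'(0)}{2\pi i}=9\sigma+9ibQ\partial_QL+9i\bar b\bar Q\partial_{\bar Q}\bar L=N'(\sigma).
\]

Consider the terms of $\cJ$ with $m\ge1$. The sine does not vanish at $\alpha=0$, so these terms have limits by the same computation. By \eqref{calJ} and \eqref{JN}, the limits are the corresponding terms of $J_0'$. The term with $m=0$ tends to
\begin{equation}\label{m0}
2\pi b\Bigl(\frac92\sum_kw_k(\sigma+ikb)^2+\frac38\bar b^2+3\mathcal R(0)\Bigr)\quad\text{at }(Q,\bar Q)\mapsto(-Q,0).
\end{equation}
By \eqref{ram}, for $\bar Q=0$, $\mathcal R(0)$ is the constant term at $\epsilon=0$ of
\[
\sum_k\frac{c_k}{4\sinh\pi b(\epsilon-ikb)\sinh\pi\bar b(\epsilon-ikb)},
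\]
that is $-\frac1{24}(b^2+\bar b^2)-\frac12b^2\sum_{k\ne0}(-1)^kc_k(q^k+q^{-k})/q_k^2$. By \eqref{sums}, \eqref{m0} equals
\[
9\pi b\sigma^2+\frac\pi4(2\bar b-b^3)+\bigl(18\pi ib^2\sigma Q\partial_Q+3\pi b^3q\partial_q\bigr)L(-Q).
\]
The last term is $3b(t\partial_t+\hbar\partial_\hbar)\partial_tF$. This is the remaining part of $J_0'$.
\end{proof}

\begin{proposition}\label{exact}
For all large $n$, $\chi_n(a)=\chi(a;\sigma_n)/N'(\sigma_n)$ in $\cT$.
\end{proposition}
\begin{proof}
Let $\sigma=\sigma_n$, and let $\Re a$ stay in a fixed closed disc in $\cC$. Then $B$ and $\bar B$ are close to 1, and a shift by $ib\delta_l$ or $i\bar b\delta_l$ changes $|I|$ by a factor bounded above and below. The matrix $\chi^{(j)}(a+ib\delta)/\chi^{(j)}(a)$, $\delta\in\{0,\delta_1,-\delta_3\}$, has rows of the sizes $(1,1,1)$, $(u^{-2},u,u)$, $(u^{-1},u^{-1},u^2)$. One term dominates its determinant, so it is invertible for large $n$. Deep inside $\cT$, define holomorphic functions $\pi_j(a)$ by requiring that $\chi_n-\sum\pi_j(a)\chi^{(j)}$ vanish at these three points.

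The two equations \eqref{sys} determine the values at all $a+ib\delta_j$ from those at $a$ and one $a+ib\delta_l$, the determinant being $2\sinh\pi b\alpha_l\ne0$. Hence the values at the vertices of an elementary triangle of the lattice determine those for the adjacent triangles. It follows that the $\pi_j$ are $ib\Lambda$-periodic, and thus bounded. Dually, $\chi_n=\sum\bar\pi_j\chi^{(j)}$ with $i\bar b\Lambda$-periodic $\bar\pi_j$. By analytic continuation, $\sum(\pi_j-\bar\pi_j)\chi^{(j)}=0$ for all $\Im a$.

Along $a-i\tau\delta_j$, $\tau\to+\infty$, the function $\chi^{(j)}$ exceeds the other two by a factor of at least $e^{(6\pi\sigma-C)\tau}$, up to a constant. So the almost periodic function $\pi_j-\bar\pi_j$ tends to zero on this line, and hence vanishes. Having a dense group of imaginary periods, $\pi_j$ is constant, and $\chi_n=\sum\pi_j\chi^{(j)}$ in all of $\cT$.

Now let $a\to0$ along rays in $\cC$. As $\chi_n\to1$ and $2\pi i\chi^{(j)}=1/a_{j+1}-1/a_{j+2}+O(1)$, the three constants are equal. Proposition~\ref{lim} gives their value.
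\end{proof}

\section{The Fredholm determinant}
Denote $\Upsilon(\kappa,a):=\Tr\op W(a)(\op H+\kappa)^{-1}=\sum_n\chi_n(a)/(E_n+\kappa)$.

\begin{proposition}
For $a\in\cC$, large real $\sigma$ and $\kappa=\kappa(\sigma)$, one has
\begin{equation}\label{trace}
\kappa'(\sigma)\Upsilon(\kappa,a)=\cJ(a;\sigma)+2\pi i\sum_\pm\sum_{j\in\frac12+\Z_{\ge0}}\frac{\pm\chi(a;\sigma\pm ij\bar b)}{1+e^{\mp2\pi iN(\sigma\pm ij\bar b)}}.
\end{equation}
\end{proposition}
\begin{proof}
Fix a large $\sigma_*<\sigma$ with $N(\sigma_*)\in\Z$, and let $f(v):=\chi(a;v)/(E(v)+\kappa)$. By Propositions~\ref{wzh} and \ref{exact} and the residue theorem, the eigenvalues greater than $E(\sigma_*)$ contribute
\[
\int_{\sigma_*}^\infty f(v)dv-\sum_\pm\int_{\sigma_*}^{\infty\pm i0}\frac{f(v)dv}{1+e^{\mp2\pi iN(v)}}.
\]
By \eqref{ImN}, the last two contours can be turned into vertical half-lines. The poles at $v=\sigma\pm ij\bar b$ give the sum in \eqref{trace}. By \eqref{calJ}, the first term is an integral of $\cJ(a;v)/(2\pi i(\kappa-\kappa(v)))$ over the lines $\Im v=\pm\bar b/2$. We close this contour at $\Re v=\sigma_*$, and the pole at $v=\sigma$ gives the term $\cJ$. Hence the difference of the two sides of \eqref{trace}, divided by $\kappa'(\sigma)$, is
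\[
\sum_{E_n<E(\sigma_*)}\frac{\chi_n(a)}{E_n+\kappa}-\frac1{2\pi i}\int_{\sigma_*-i\bar b/2}^{\sigma_*+i\bar b/2}\frac{\cJ(a;v)dv}{\kappa-\kappa(v)}-\sum_\pm\int_{\sigma_*}^{\sigma_*\pm i\infty}\frac{f(v)dv}{1+e^{\mp2\pi iN(v)}}.
\]
For large $\kappa$, this is a convergent series $\sum_{l\ge0}(-1)^lh_l(a)\kappa^{-l-1}$ with coefficients holomorphic in $\cT$. By \eqref{sys} and \eqref{calJ}, $h_{l+1}=\cD_+h_l$ deep inside $\cT$. It is therefore enough to show that $h_0=0$ on $\cC$.

Let $\varphi\in C_c^\infty(\cC)$. The operator $\int\varphi(a)\op W(a)da$ is of trace class with trace $\varphi(0)=0$, and $\kappa(\op H+\kappa)^{-1}\to1$ strongly. Thus $\int\varphi\,\kappa\Upsilon\,da\to0$ as $\sigma\to\infty$. The integral of $\varphi$ against the right hand side of \eqref{trace} also tends to zero, by the Riemann--Lebesgue lemma and \eqref{ImN}. As $\kappa'/\kappa\to2\pi b$, we get $\int\varphi h_0\,da=0$.
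\end{proof}

\begin{theorem}\label{thm2}
For every $\hbar>0$, there is $\sigma_0$ such that
\begin{equation}\label{TSST}
\det\bigl(1+\kappa(\sigma)\op H^{-1}\bigr)=\sum_{n\in\Z}e^{J(\sigma+in\bar b)},\qquad\Re\sigma>\sigma_0.
\end{equation}
All eigenvalues $E_n>E(\sigma_0)$ are simple, and they are given by $E_n=E(\sigma_n)$ with
\[
N(\sigma_n)=n+\tfrac12.
\]
\end{theorem}
\begin{proof}
Let $a\to0$ in \eqref{trace}. The sum converges uniformly by \eqref{ImN} and the smoothness of $B$. By Proposition~\ref{lim}, the right hand side tends to $\partial_\sigma\log\Xi_0$. Thus,
\begin{equation}\label{A0}
\det(1+\kappa(\sigma)\op\rho_b)=e^{A_0(b)}\Xi_0(\sigma)
\end{equation}
with a real constant $A_0(b)$. This extends analytically to the half-plane of Proposition~\ref{prod}. Quadratic irrationals being dense, it then holds for all $b>0$, with smooth $A_0$.

{\bf The eigenvalues}. By \eqref{ImN}, the zeros of $\Xi_0$ are simple, and they correspond to $\kappa=-E(v)$ with real $v$ and $N(v)\in\frac12+\Z$. Let $N(\sigma_*)\in\Z$. Along the segment from $\sigma_*-i\bar b/2$ to $\sigma_*+i\bar b/2$, the increment of $J_0$ is $2\pi iN(\sigma_*)$, and those of the logarithms of the two products are $\mp\log2$. So there are exactly $N(\sigma_*)$ eigenvalues below $E(\sigma_*)$. By \eqref{ImN}, it remains to prove that $A_0(b)=A(2\pi b^2)$.

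{\bf The derivative of $A_0$}. The explicit kernel shows that $\op W(a/2)\op\rho_b$ is Hilbert--Schmidt for $\Im a$ near the segment $[0,b\delta_3]$. Hence $\op\rho_b\op W(a)\op\rho_b$ and $\Upsilon(\kappa,a)-\Upsilon(0,a)$ are holomorphic there. The resolvent identity gives
\[
\partial_b\op\rho_b=-\sum_j(i\delta_j\cdot\nabla)\,\op\rho_b\op W(a)\op\rho_b\big|_{a=ib\delta_j}
\]
for $b<1$, and then for all $b$ by analyticity. By the cyclic symmetry,
\begin{equation}\label{HF}
\partial_b\log\det(1+\kappa\op\rho_b)=3(i\delta_3\cdot\nabla)\bigl(\Upsilon(\kappa,a)-\Upsilon(0,a)\bigr)\big|_{a=ib\delta_3}.
\end{equation}
By \eqref{A0}, as $\sigma\to\infty$, the left hand side is $A_0'(b)$ plus an odd polynomial in $\sigma$ plus $o(1)$.

Let $b^2$ be again a quadratic irrational. We continue \eqref{trace} to $ib\delta_3+a$ with $a$ on a ray in $\cC$. Up to terms whose expansions along the ray have coefficients exponentially small in $\sigma$, $\Upsilon(\kappa,ib\delta_3+a)$ is
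\[
\frac i{2b}\left(\frac{\sinh(\pi ba_2)\Gamma_b(a_2)\Gamma_b(-a_3)e^{2\pi i\sigma\alpha_1}}{\sinh(\pi b\alpha_1)\sinh(\pi\bar b\alpha_1)\Gamma_b(\alpha_1)}-\frac{\sinh(\pi ba_1)\Gamma_b(a_3)\Gamma_b(-a_1)e^{2\pi i\sigma\alpha_2}}{\sinh(\pi b\alpha_2)\sinh(\pi\bar b\alpha_2)\Gamma_b(\alpha_2)}\right).
\]
On the other hand, the kernel of $\op\rho_b$ and \eqref{ram} give
\[
\Upsilon(0,ib\delta_3+a)=\frac{\Gamma_{\sqrt3b}(-\alpha_1/\sqrt3)\Gamma_{\sqrt3b}(-\alpha_2/\sqrt3)}{2\sqrt3\,ib\sinh(\pi\bar b\alpha_3/3)\Gamma_{\sqrt3b}(\alpha_3/\sqrt3)}.
\]
By \eqref{Phi}, the coefficient of $x^3$ in $\log(2\pi ix\Gamma_b(x))$ is
\[
\beta(b)=\frac i6\int_0^\infty\frac{(e^{bw}+e^{\bar bw})w^2dw}{(e^{bw}-1)(e^{\bar bw}-1)}=\frac{\pi^2}{6i}\frac d{db}A_c(2b^2).
\]
The linear terms of these logarithms cancel in each ratio, and the even terms contribute only to even degrees in $a$. So, for $\sigma=0$, the terms of degree one in the two expressions above are $3\beta(b)\alpha_3/(4\pi^2)$ and $\sqrt3\beta(\sqrt3b)\alpha_3/(4\pi^2)$. Comparing the constant terms in \eqref{HF}, we obtain
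\[
A_0'(b)=\frac{3i}{2\pi^2}\bigl(3\beta(b)-\sqrt3\beta(\sqrt3b)\bigr)=\frac d{db}A(2\pi b^2).
\]
By continuity, $A_0(b)-A(2\pi b^2)$ is a constant.

{\bf The limit $b\to0$}. This constant is zero if each of $A(2\pi b^2)$, $\log\Xi_0$ and $\log\det(1+\kappa\op\rho_b)$ has the form $Cb^{-2}+o(1)$ for a fixed large $\kappa$. For $A$, this is clear from the definition.

After the substitution $w\mapsto bw$, the estimates of Proposition~\ref{prod} hold for $b^2N$ and $b^2J_0$ as functions of $t$, uniformly in $b\le1$. So \eqref{A0} applies for our $\kappa$ and all small $b$. The products in $\Xi_0$ tend to 1 by \eqref{ImN}. The mirror map and $b^2$ times the new integrand of \eqref{Jint} are even in $b^2$. Hence $b^2J_0=C+O(b^4)$.

Finally, we use the Weyl calculus~\cite{Zwo} in the variables $by$, $bz$, with the small parameter $b^2$. By \eqref{Phi}, $\log V=-\frac23\log(2\cosh\pi by)+O(b^4)$ uniformly, with all derivatives in $by$. Thus, $\op\rho:=V^{1/2}KV^{1/2}$ has the symbol $\varrho+O(b^4)$ in the Schwartz class, where $\varrho:=(2\cosh\pi by)^{-2/3}K(z)$. Let $\op m$ have the symbol $\varrho/(1+\kappa\varrho)$. Its Poisson bracket with $\varrho$ vanishes, so $(1+\kappa\op\rho)\op m-\op\rho$ has a symbol $O(b^4)$ and trace norm $O(b^2)$. As $\op\rho\ge0$,
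\[
\Tr\op\rho(1+\kappa\op\rho)^{-1}=\Tr\op m+O(b^2)=C(\kappa)b^{-2}+O(b^2),
\]
locally uniformly in $\kappa\ge0$. Integration in $\kappa$ completes the proof.
\end{proof}

\begin{remark}
We have not determined the best value of $\sigma_0$, so the condition $N(\sigma_n)=n+\frac12$ is not claimed for the finitely many levels below $E(\sigma_0)$. These levels are nevertheless determined by \eqref{TSST}, whose left hand side is an entire function of $\kappa$.
\end{remark}

\end{document}
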